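\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ques}[equation]{Question}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hBP}{\widehat{BP}}
\newcommand{\BPn}[1]{\widehat{BP}\langle #1\rangle}
\newcommand{\qform}[1]{\langle #1\rangle}
\newcommand{\pform}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
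\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[The classifying spaces of $E_8$ and $\PGL_n$]{The Killing form of $A_1^8$ and the classifying spaces of $E_8$ and $\PGL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55R35 (11E72, 14C15, 20G41, 55N22)}

\begin{abstract}
We prove that the classifying space of $E_8$ has Morava $K$-theory in odd degrees at the prime 2, that its complex cobordism is not both even and torsion-free, that its motive is not mixed Tate, and that its Chow ring over a suitable field is not finitely generated. The same holds for $\HSpin_{16}$, and at the prime $p$ for $\PGL_n$ whenever $p^3$ divides $n$. In particular, the conjecture of Kono and Yagita that $BP^*(BG)$ is even and torsion-free fails for simple Lie groups. For $E_8$, the obstruction is the Arason invariant of the Killing form of a subgroup of type $A_1^8$.
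\end{abstract}

\maketitle

Kono and Yagita \cite{KY} conjectured that $BP^*(BG)$ is concentrated in even degrees and torsion-free for every compact Lie group $G$. By \cite{RWY}, this would follow if the Morava $K$-theories of $BG$ were even, as Hopkins, Kuhn, and Ravenel \cite{HKR} had conjectured for finite groups. There are finite groups with odd Morava $K$-theory \cite{Kriz, KrizLee}. For connected groups the computations have supported the conjecture: it holds, for example, for $\PGL_p$ at the prime $p$ and for $E_8$ at the prime 5 \cite{KaY}. The parallel problem in algebraic geometry is whether the motive of $BG$ is mixed Tate, or at least whether the Chow ring of $BG$ is insensitive to extension of the base field. Totaro \cite{To:motive} showed that the answer is negative as soon as $BG$ has nontrivial unramified cohomology, and so obtained finite counterexamples. No such cohomology is known for $E_8$ or $\PGL_n$, and there is none in degree 3 \cite{G:nr, Sa:H3}.

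We answer both problems negatively for $E_8$, for $\HSpin_{16}$, and for $\PGL_n$ when $n$ is divisible by the cube of a prime; see Theorems \ref{top.thm} and \ref{chow.thm}. We know of no earlier simple group for which either answer was shown to be negative. The nearest result seems to be that of Fan \cite{Fan}, who showed that the mod $p$ cohomology of $B\PGL_{p^2}$, for $p$ odd, is not detected on elementary abelian subgroups.

Part 1 (\S\S\ref{incl.sec}--\ref{pgl.sec}) follows the method of Garibaldi \cite{G:16}, who studied the Rost invariant and the Killing form of $E_8$ by restricting them to a product of groups of type $A_1$ inside $\HSpin_{16}$. We use a product of eight such groups. The Arason invariant of its Killing form turns out to be nonzero and unramified on the centralizer of a subgroup $(\Z/2)^5$ of $E_8$. For $\PGL_n$, a Brauer class found by Saltman plays the same role.

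Part 2 (\S\S\ref{ess.sec}--\ref{top.sec}) treats cobordism and Part 3 (\S\S\ref{chow.sec}--\ref{ques.sec}) treats Chow rings. In each we show that the expected property fails for the centralizer, and that it would be inherited by the centralizer if it held for the ambient group.

\tableofcontents

\subsection*{Notation and conventions}
Algebraic groups are reductive over $\CC$ and need not be connected. All base fields contain $\CC$, so $-1$ is a square and $2 = 0$ in the Witt ring. We write $\pform{a} = \qform{1, a}$, and $e_d \colon I^d F \to H^d(F, \Z/2)$ for the Clifford invariant ($d=2$) and the Arason invariant ($d=3$).

In topology, $BH$ is the classifying space of $H(\CC)$, equivalently of a maximal compact subgroup. In algebraic geometry we use the approximations $X = U/H$ of \cite{To:chow}, where $U$ is an open subset of a representation on which $H$ acts freely, with complement of large codimension. The generic fiber of $U \to X$ is the \emph{generic $H$-torsor}.

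A cohomological invariant of $H$ is \emph{unramified} if its value on every $H$-torsor over every field $K((t))$ has residue zero. In that case its value on the generic torsor lies in the unramified cohomology of $\CC(X)$.

\part{Unramified invariants of two centralizers}

\section{$A_1^8 \subset E_8$} \label{incl.sec}

\begin{para} \label{code}
Put $V = \F_2^3$. By a \emph{plane} we mean an affine plane in $V$. A function from $V$ to an abelian group of exponent 2 is \emph{affine} if it is a homomorphism plus a constant, equivalently if its sum over every plane is zero. Let $\Gamma \cong (\Z/2)^4$ be the group of affine functions $V \to \F_2$, i.e., the extended Hamming code. The support of a nonzero element of $\Gamma$ is a plane or all of $V$.

Fix a maximal torus $T$ of $E_8$, and identify its character and cocharacter groups with the root lattice $\Lambda$. There are pairwise orthogonal roots $\alpha_x$, $x \in V$, such that
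\[
\Lambda = \Big\{ \tfrac12 \sum_x m_x \alpha_x \ \Big|\ m_x \in \Z, \ (m_x \bmod 2)_x \in \Gamma \Big\},
\]
see \cite[Ch.~7]{CS}. The roots are the $\pm\alpha_x$ and the $\frac12 \sum_{x \in P} \pm \alpha_x$ for $P$ a plane.

Let $L$ be the subgroup generated by the root subgroups for the $\pm \alpha_x$. It contains $T$. A product $\prod \alpha_x^\vee(-1)^{\gamma(x)}$ is trivial if and only if $\sum \gamma(x) \alpha_x$ lies in $2\Lambda$, so there is a central extension
\begin{equation} \label{L.ext}
1 \longrightarrow \Gamma \longrightarrow \prod_{x \in V} \SL_2 \longrightarrow L \longrightarrow 1 .
\end{equation}
\end{para}

Put $\omega = \frac12 \sum \alpha_x \in \Lambda$. Let $A \cong (\Z/2)^5$ be the subgroup of $T$ generated by $\omega(-1)$ and the elements $\alpha_x^\vee(-1)$. We write $C$ for the centralizer of $A$ in $E_8$.

\begin{lem} \label{cent}
We have $T \subset C \subset L$. The group $C$ normalizes $T$, and $C/T$ is the copy of $\Gamma$ in the Weyl group that acts by $\alpha_x \mapsto (-1)^{\gamma(x)} \alpha_x$.
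\end{lem}

\begin{proof}
The roots $\pm\alpha_x$ take the value $-1$ on $\omega(-1)$. A root supported on a plane $P$ takes the value $-1$ on $\alpha_x^\vee(-1)$ for $x \in P$. So no root is trivial on $A$. Hence $T$ is the identity component of $C$, and $C/T$ consists of the elements $w$ of the Weyl group that fix $\omega$ and each $\alpha_x$ modulo $2\Lambda$.

Roots that are congruent modulo $2\Lambda$ agree up to sign. Therefore $w\alpha_x = (-1)^{\gamma(x)} \alpha_x$ for some $\gamma \colon V \to \{0,1\}$. Then $\omega - w\omega = \sum \gamma(x) \alpha_x$, which lies in $2\Lambda$ exactly when $\gamma$ is in $\Gamma$. Every such $w$ is a product of reflections in the $\alpha_x$, so it is represented in $L$.
\end{proof}

\begin{para} \label{between}
It follows that $C$ is the centralizer of $A$ in every group $G$ with $C \subset G \subset E_8$. Besides $E_8$ and $L$, this applies to the centralizer of $\omega(-1)$. That group has 112 roots, and is the subgroup $\HSpin_{16}$ of \cite[\S5]{G:16}.
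\end{para}

\section{The invariant $f$} \label{f.sec}

\begin{para}
The adjoint representation of $L$ on its Lie algebra $\fl = \bigoplus_x \mathfrak{sl}_2$ preserves the Killing form. The resulting map $\prod \SL_2 \to \SO(\fl)$ lifts to $\Spin(\fl)$, and the lift sends the element $-1$ of each factor $\SL_2 = \Spin_3$ to $-1$. Elements of $\Gamma$ have supports of even size, so we obtain a homomorphism
\[
\rho \colon L \to \Spin(\fl) = \Spin_{24}.
\]

Let $\xi$ be an $L$-torsor over a field $F$. The eight projections $L \to \PGL_2$ give quaternion algebras $Q_x$. Write $n_x$ for the norm form of $Q_x$. The Killing form of $\fl$ twisted by $\xi$ is the orthogonal sum of the pure parts of the $n_x$. It is therefore Witt-equivalent to $\sum n_x$, and it lies in $I^3F$ because of $\rho$.
\end{para}

\begin{defn}
We put $f(\xi) := e_3\big( \sum_x n_x \big) \in H^3(F, \Z/2)$.
\end{defn}

When the classes $[Q_x]$ form a subgroup of order 8 in $\Br F$, this is the invariant $f_3$ of Qu\'eguiner-Mathieu and Tignol \cite{QT}.

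\begin{rmk}
Each factor $\SL_2$ has Rost multiplier 1 in $E_8$ and 2 in $\Spin(\fl)$. By the description of degree 3 invariants in \cite{M:deg3}, $f$ is thus the restriction to $L$ of twice the Rost invariant of $E_8$. By \cite[\S13]{G:16}, it is then also the Arason invariant of the reduced Killing form of the twisted $E_8$. We will not use this remark.
\end{rmk}

\begin{para} \label{data}
Now let $\xi$ be a $C$-torsor. The characters $C \to \Gamma \to \F_2$, $\gamma \mapsto \gamma(x)$, give square classes $d_x \in F^\times/F^{\times 2}$. We have:
\begin{enumerate}
\item \emph{The functions $x \mapsto d_x$ and $x \mapsto [Q_x]$ are affine.} Indeed, the first comes from $H^1(F, \Gamma)$, and the second comes from $H^2(F, \Gamma)$ by \eqref{L.ext}.
\item \emph{For each $x$ there is some $b_x \in F^\times$ with $Q_x \cong (d_x, b_x)$.} Indeed, the $x$-th projection maps $C$ into the normalizer of a maximal torus of $\PGL_2$. So $Q_x$ contains the quadratic \'etale algebra of discriminant $d_x$.
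\end{enumerate}
\end{para}

\section{Residue computation} \label{res.sec}

\begin{prop} \label{unram}
The restriction of $f$ to $C$ is unramified.
\end{prop}

\begin{proof}
Let $\xi$ be a $C$-torsor over $F = K((t))$. Write
\[
[Q_x] = B_x + (\chi_x, t) \quad \text{and} \quad d_x = \delta_x t^{\varepsilon_x},
\]
where $B_x$ is a 2-torsion class in $\Br K$, the elements $\chi_x$ and $\delta_x$ are in $K^\times/K^{\times 2}$, and $\varepsilon_x \in \F_2$. The functions $B$, $\chi$, $\delta$, $\varepsilon$ are affine by \ref{data}(1). Put
\[
Z = \{ x \mid \chi_x = 1 \} \quad \text{and} \quad P = \{ x \mid \varepsilon_x = 0 \}.
\]
Each of these is empty or an affine subspace of $V$.

We use \ref{data}(2). If $x \notin P$, then after multiplying $b_x$ by $d_x$ if necessary we may take $b_x$ in $K^\times$. If $x \in P$, then $\chi_x$ is a power of $\delta_x$. Hence
\begin{equation} \label{two.facts}
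B_x = (\chi_x, \delta_x) \ \text{ for $x \notin P$}, \qquad \chi_x = \delta_x \ \text{ for $x \in P \setminus Z$}.
\end{equation}

\smallskip
\noindent\emph{Step 1: the residue of $f(\xi)$ is $\sum_{x \in Z} B_x$.}
For $x \in Z$, the algebra $Q_x$ is defined over $K$, and the second residue form of $n_x$ is zero. For $x \notin Z$, we have $Q_x \cong (\chi_x, t u_x)$ for some $u_x \in K^\times$. In that case $B_x = (\chi_x, u_x)$, and the second residue form of $n_x$ is
\[
\qform{u_x} \pform{\chi_x} = \pform{\chi_x} + \pform{\chi_x, u_x} \quad \in W(K).
\]
Since $\chi$ is affine, the form $\sum_{x \notin Z} \pform{\chi_x} = \sum_{x \in V} \qform{\chi_x}$ is similar to a 3-fold Pfister form. So it lies in $I^3K$. The residue of $f(\xi)$ is the Clifford invariant of the second residue form of $\sum n_x$, which is therefore $\sum_{x \notin Z} B_x$. This equals $\sum_{x \in Z} B_x$ because $B$ is affine.

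\smallskip
\noindent\emph{Step 2: this sum is zero.}
That is clear if $Z$ has 0, 4, or 8 elements, so we assume that it has 1 or 2. By \eqref{two.facts}, $B_x = 0$ for $x \in Z \setminus P$. Thus we may also assume that $P$ meets $Z$, so $P$ is a plane or all of $V$.

Suppose that $P \setminus Z$ spans $P$ as an affine space. Then $\chi = \delta$ on all of $P$ by \eqref{two.facts}. For $x \in Z \cap P$ this gives $d_x = 1$, so $Q_x$ is split and $B_x = 0$.

In the only other case, $P$ is a plane that contains $Z = \{ z, z + v \}$. Write $P \setminus Z = \{ y, y + v \}$. An affine function that agrees at two points differing by $v$ is invariant under translation by $v$. This applies to $\chi$, using the points of $Z$. It then applies to $\delta$, using $y$ and $y+v$. Finally it applies to $B$, using two points outside $P$ and \eqref{two.facts}. Hence $B_z + B_{z+v} = 0$.
\end{proof}

\section{$f$ is not zero on $C$} \label{nonzero.sec}

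We write $\hBP$ for the $p$-completed Brown--Peterson spectrum; in this section $p = 2$. A class in $H^k(X, \Z)$ \emph{lifts} if its image in $H^k(X, \Z_p)$ comes from $\hBP^k(X)$. Chern classes lift. So do the classes of algebraic cycles on a classifying space, by \cite[\S2]{To:chow}.

Let $\lambda \in H^4(BL, \Z)$ be the pullback along $\rho$ of the generator $p_1/2$ of $H^4(B\Spin_{24}, \Z)$. Thus $2\lambda = -c_2(\fl)$. We use the same letter for its restrictions to subgroups.

\begin{lem} \label{dict}
Let $H$ be a subgroup of $L$. If $f$ vanishes on the generic $H$-torsor, then $\lambda \in H^4(BH, \Z)$ lifts.
\end{lem}

\begin{proof}
We use two facts about a smooth variety $X$. First, the sequence
\[
0 \to \CH^2 X \to H^4_\et(X, \Z(2)) \to H^3(\CC(X), \Q/\Z(2))
\]
is exact \cite[Th.~1.1]{Kahn}. Second, a spin bundle on $X$ has a functorial characteristic class $\gamma_2 \in H^4_\et(X, \Z(2))$ with $2\gamma_2 = \pm c_2$, and the image of $\gamma_2$ in the last group is the Arason invariant of the generic fiber \cite{EKLV}.

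The image of $\gamma_2$ in $\varprojlim_m H^4(X, \Z/m) = H^4(X, \Z) \otimes \widehat{\Z}$ is $\pm p_1/2$. This may be checked on $B\Spin_{24}$, where that group is torsion-free. Now take for $X$ an approximation of $BH$. By hypothesis $\gamma_2$ lies in $\CH^2 X$, so $\lambda$ is the class of an algebraic cycle.
\end{proof}

\begin{lem} \label{nolift}
The class $\lambda \in H^4(BC, \Z)$ does not lift.
\end{lem}

\begin{proof}
Fix $x \in V$ and restrict along $\alpha_x^\vee \colon \Gm \to C$. Write $c$ for the generator of $H^2(B\Gm, \Z)$. The nonzero weights of $\Gm$ on $\fl$ are $\pm 2$, so $\lambda$ restricts to $2c^2$.

For $\eta \in K^0(BC; \Z_2)$, let $\phi(\eta) \in \frac12\Z_2$ be the coefficient of $c^2$ in the Chern character of the restriction of $\eta$. Suppose that $\lambda$ lifts. The ring maps $BP \to MU_{(2)} \to ku_{(2)}$ give a class in $ku^4(BC; \Z_2)$ lying over $\lambda$. Its image $\eta$ in $K^0(BC; \Z_2)$ has $\phi(\eta) = 2$. We get a contradiction by showing that $\phi$ takes its values in $4\Z_2$.

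The map $\phi$ factors through $K^0(\CC P^2; \Z_2)$. By the Atiyah--Segal theorem \cite{AS}, the image of $K^0(BC; \Z_2)$ in that group is spanned over $\Z_2$ by representations of $C$. For a representation, $\phi$ is $\frac12 \sum m_x^2$, summed over the weights $\frac12 \sum_y m_y \alpha_y$ with multiplicity. By Lemma \ref{cent}, the weights are permuted by $\Gamma$, which only changes the signs of the $m_y$. So it suffices to show that $|O| \, m_x^2$ is divisible by 8 for every $\Gamma$-orbit $O$ in $\Lambda$.

If $m_x$ is even and nonzero, this holds because $\Gamma$ contains $-1$, so that $|O|$ is even. If $m_x$ is odd, then by \ref{code} the $m_y$ are odd for all $y$ in some plane. At most two elements of $\Gamma$ vanish on that plane, so $|O|$ is 8 or 16.
\end{proof}

\begin{thm} \label{C.thm}
The invariant $f$ of $C$ is unramified, and it is nonzero on the generic $C$-torsor. The class $\lambda$ does not lift on $BC$, but it lifts on $BS$ for every diagonalizable subgroup $S$ of $C$.
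\end{thm}

\begin{proof}
All but the last claim follow from Prop.~\ref{unram} and the two lemmas. An approximation of $BS$ is a rational variety, so its unramified cohomology vanishes in positive degrees. By Prop.~\ref{unram}, $f$ is zero on the generic $S$-torsor, and Lemma \ref{dict} applies.
\end{proof}

\section{A centralizer in $\PGL_n$} \label{pgl.sec}

The Brauer class in this section is essentially the one that Saltman \cite{Sa:mult} found on a generic crossed product. We include the short proofs.

\begin{para}
Let $p$ be a prime, let $n = p^3 m$, and put $\Delta = (\Z/p)^3$. Write $\CC^n = \bigoplus_{\sigma \in \Delta} W_\sigma$ with $\dim W_\sigma = m$. The character group of $\Delta$ acts on $W_\sigma$ by evaluation at $\sigma$. Let $A' \cong (\Z/p)^3$ be its image in $\PGL_n$. The centralizer of $A'$ is
\[
C' = \widetilde{C}/\Gm, \quad \text{where} \quad \widetilde{C} = \Big( \prod_\sigma \GL(W_\sigma) \Big) \rtimes \Delta .
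\]
A $C'$-torsor $\xi$ over $F$ gives a central simple algebra $D$ of degree $n$. We put
\[
g(\xi) := (n/p)\, [D] \quad \in H^2(F, \Z/p).
\]
Likewise, let $\beta \in H^3(BC', \Z)$ be $n/p$ times the class of the central extension $\widetilde{C} \to C'$.
\end{para}

\begin{prop} \label{pgl.prop}
The invariant $g$ is unramified, and it is nonzero on the generic $C'$-torsor. The class $\beta$ has order $p$, and it restricts to zero on every diagonalizable subgroup of $C'$.
\end{prop}

\begin{proof}
The class of the extension is killed by $j$ if and only if the $j$-th power character of $\Gm$ extends to $\widetilde{C}$. A character of $\widetilde{C}$ is a power of the determinant on $\prod \GL(W_\sigma)$. So the class has order $n$, and $\beta$ has order $p$. For an approximation $X$ of $BC'$, the group $\Br X$ injects into $\Br \CC(X)$, and $\Br X \to H^3(X, \Z)$ sends the class given by $g$ to $\pm\beta$. Hence $g$ is nonzero on the generic torsor.

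Any two elements of $\widetilde{C}$ map into a subgroup of index $p$ in $\Delta$, so they preserve a common subspace of dimension $n/p$. If their commutator is a scalar $\zeta$, then taking determinants on that subspace gives $\zeta^{n/p} = 1$. Thus, over a diagonalizable subgroup of $C'$, the extension by $\Gm$ with class $\beta$ is commutative. It therefore splits.

Finally, let $\xi$ be a $C'$-torsor over $F = K((t))$. Its image in $H^1(F, \Delta)$ is split by a Galois field extension $E/F$ whose group embeds in $\Delta$. Over $E$ the torsor reduces to $(\prod \GL(W_\sigma))/\Gm$, so $m[D_E] = 0$. The inertia group of $E/F$ is cyclic, so the ramification index divides $p$. If $\chi \in H^1(K, \Q/\Z)$ is the residue of $[D]$, it follows that $mp\chi$ vanishes over the residue field of $E$. The Galois group of that field over $K$ is killed by $p$. Hence $mp^2\chi = 0$, which says that $g(\xi)$ has residue zero.
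\end{proof}

\part{Complex cobordism}

Fix a prime $p$. The groups $\hBP^k(X)$ are compact for a finite complex $X$. Hence for a complex of finite type, such as $BH$, they are the inverse limits of the groups of the finite subcomplexes.

\section{Classes that vanish on abelian subgroups} \label{ess.sec}

\begin{para}
Write $\BPn{j}$ for the $p$-completed truncated Brown--Peterson spectrum, so that $\BPn{0} = H\Z_p$. Multiplication by $v_j$ gives exact sequences
\[
\BPn{j}^k(X) \longrightarrow \BPn{j-1}^k(X) \xrightarrow{\ \partial_j\ } \BPn{j}^{k + 2p^j - 1}(X).
\]
By Wilson's splitting theorem \cite{Wi}, for every space $X$:
\begin{equation} \label{wilson}
\text{$\hBP^k(X) \to \BPn{j}^k(X)$ is onto if $k \le 2(1 + p + \dots + p^j)$.}
\end{equation}
\end{para}

\begin{lem} \label{ess}
Suppose that $\hBP^*(BH)$ is torsion-free, and let $0 < k \le 2(1 + p + \dots + p^j)$. Let $u \in \BPn{j}^k(BH)$ be a class that is killed by $p$ and restricts to zero on every diagonalizable subgroup of $H$. Then $u = 0$.
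\end{lem}

\begin{proof}
Let $Y$ be the $k$-th space of the $\Omega$-spectrum $\BPn{j}$, and view $u$ as a based map $BH \to Y$. Let $u^{(i)} \colon BH \to Y^{\wedge i}$ be the map $x \mapsto u(x) \wedge \dots \wedge u(x)$. Put
\[
\fa_r := \sum_{i \ge r} \big( \text{image of the reduced $\hBP$-cohomology of $Y^{\wedge i}$ under $u^{(i)}$} \big).
\]
By \eqref{wilson} applied to $Y$, the class $u$ is the image of an element of $\fa_1$. So it suffices to show that $\fa_1$ is a torsion group.

We first claim that $p\fa_r \subset \fa_{r+1}$. Stably, $Y^p$ is the wedge of the smash products $Y^{\wedge J}$ for nonempty subsets $J$ of $\{1, \dots, p\}$. So the addition $Y^p \to Y$ is stably the sum of the $p$ projections and of maps that factor through the $Y^{\wedge J}$ with $|J| \ge 2$. The composition
\[
BH \longrightarrow Y^p \wedge Y^{\wedge (i-1)} \longrightarrow Y^{\wedge i},
\]
where the first map is $u$ in every coordinate and the second is addition in the first factor, is null because $pu = 0$. Pulling back a reduced class $b$ along it shows that $p \, u^{(i)*}(b)$ lies in $\fa_{i+1}$. This proves the claim.

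Next we show that $\fa_N = 0$ for some $N$. Let $H_c$ be a maximal compact subgroup of $H$, and let $\mathcal{F}$ be the manifold of complete flags in a faithful unitary representation of $H_c$. The stabilizers of $H_c$ on $\mathcal{F}$ are abelian. Cover $\mathcal{F}$ by finitely many, say $N$, tubular neighborhoods of orbits. Then the Borel construction $\mathcal{F}_{hH_c}$ is covered by $N$ open sets, each homotopy equivalent to $BS$ for a diagonalizable subgroup $S$ of $H$. The map $u$ is null on each of these sets. By the usual Lusternik--Schnirelmann argument, $u^{(i)}$ is null on $\mathcal{F}_{hH_c}$ for $i \ge N$. But $\hBP^*(BH)$ injects into $\hBP^*(\mathcal{F}_{hH_c})$ by the projective bundle theorem. Hence $\fa_N = 0$ and $p^N \fa_1 = 0$.
\end{proof}

\begin{prop} \label{bad}
\begin{enumerate}
\item For $p = 2$, the ring $\hBP^*(BC)$ is not both torsion-free and concentrated in even degrees.
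\item The ring $\hBP^*(BC')$ is not torsion-free.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that it is both, and consider $u = \partial_2 \partial_1 \lambda \in \BPn{2}^{14}(BC)$. We have $2u = 0$, because $2\lambda = -c_2(\fl)$ lifts. By Th.~\ref{C.thm}, $u$ vanishes on diagonalizable subgroups. As $14 = 2(1 + 2 + 4)$, Lemma \ref{ess} gives $u = 0$.

So $\partial_1 \lambda$ comes from $\BPn{2}^7(BC)$. That group is zero, being a quotient of $\hBP^7(BC)$ by \eqref{wilson}. Hence $\lambda$ comes from $\BPn{1}^4(BC)$, and so it lifts by \eqref{wilson}. This contradicts Lemma \ref{nolift}.

(2) Suppose that it is torsion-free. By Prop.~\ref{pgl.prop} and Lemma \ref{ess}, the class $\partial_1 \beta \in \BPn{1}^{2p+2}(BC')$ is zero. So $\beta$ lifts by \eqref{wilson}, and in particular it comes from $ku^3(BC'; \Z_p)$. The third space of $ku$ is $\mathrm{SU}$, so this group is a summand of $K^1(BC'; \Z_p)$. By \cite{AS}, $K^1(BC')$ is zero and $K^0(BC')$ is a noetherian ring, so its $p$-torsion has bounded exponent. Therefore $K^1(BC'; \Z_p) = 0$. This is impossible, since $\beta$ has order $p$.
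\end{proof}

\section{Passing to centralizers} \label{cent.sec}

For finite groups, Barthel and Stapleton \cite{BS} proved by character theory that evenness of Morava $E$-theory is inherited by centralizers, with a shift in height. We need a statement for $\hBP$ and Lie groups. We obtain it from the fixed point construction of Quillen \cite{Qu} and a variant of the argument of Duflot \cite{Du}.

\begin{para} \label{setup}
Let $a \in G$ have order $p$, and let $H$ be its centralizer in $G$. Embed $G$ in some $\GL_N$, let $R$ be the centralizer of $a$ in $\GL_N$, and put $M = \GL_N/G$.

The fixed locus $M^a$ is smooth and closed in $M$. At each of its points the Lie algebra of $R$ maps onto its tangent space, because taking $a$-invariants is exact. So every $R$-orbit in $M^a$ is open, and hence also closed. The orbit of the base point gives an $R$-equivariant closed embedding
\[
\iota \colon R/H \to M.
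\]
Its normal bundle corresponds to a representation $\nu = \bigoplus_{k=1}^{p-1} \nu_k$ of $H$, where $a$ acts on $\nu_k$ by $e^{2\pi i k/p}$. We record two facts.
\begin{enumerate}
\item The $R$-equivariant cohomology of $R/H$ is the cohomology of $BH$. That of $M$ is the $G$-equivariant cohomology of $\GL_N/R$, which is a bundle of affine spaces over a flag variety of $\CC^N$. It is therefore a finite free module over the cohomology of $BG$, with a basis of polynomials in Chern classes. This holds for $\hBP$ and for Chow rings over any field.
\item The automorphism $\theta \colon (i, h) \mapsto (i, a^i h)$ of $\Z/p \times H$ pulls $\nu$ back to $\bigoplus_k \psi^k \otimes \nu_k$, where $\psi$ is the standard character of $\Z/p$.
\end{enumerate}
\end{para}

Write $[p](c)$ for the $p$-series of the formal group law of $\hBP$. Put $v_0 = p$ and $I_j = (v_0, \dots, v_{j-1})$.

\begin{lem} \label{landweber}
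Let $X$ be a finite complex, and let $\mathcal{M}$ be $\hBP^*(X)$ or $\hBP^*(X; \Z/p)$. Then multiplication by $[p](c)$ on $\mathcal{M}[[c]]$ is injective, and so is the map $\mathcal{M} \to \mathcal{M}((c))/[p](c)$.
\end{lem}

\begin{proof}
By Landweber's filtration theorem \cite{La}, $\mathcal{M}$ has a finite filtration whose quotients are shifts of modules $\hBP^*/I_j$ with $0 \le j < \infty$. By the snake lemma, the two assertions together are preserved by extensions. So we may assume that $\mathcal{M} = \hBP^*/I_j$. This is a domain, and over it $[p](c) = v_j c^{p^j} + (\text{higher terms})$. That gives the first assertion.

For the second, suppose that $[p](c)$ divides $c^N x$ for some nonzero $x \in \mathcal{M}$. Choose $s > j$ such that $x$ involves only the $v_i$ with $i < s$. Let $\mathcal{O}$ be $\Z_p$ if $j = 0$ and $\F_p[[t]]$ otherwise, and let $\pi$ be its uniformizer. As $\pi\mathcal{O}$ is infinite, there is a ring homomorphism $\mathcal{M} \to \mathcal{O}$ that sends $v_0, \dots, v_{s-1}$ into $\pi\mathcal{O}$, sends $v_s$ to 1, and does not kill $v_j x$.

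The ring $\mathcal{O}[[c]]$ is factorial, so the image of $[p](c)$ is a unit times a monomial in $c$ and $\pi$. Modulo $\pi$ this image has order $p^s$ in $c$, so the monomial is $c^{p^s}$. But the coefficient of $c^{p^j}$ is nonzero, a contradiction.
\end{proof}

\begin{prop} \label{inherit}
Let $H$ be the centralizer in $G$ of an elementary abelian $p$-subgroup. If $\hBP^*(BG)$ is torsion-free, then so is $\hBP^*(BH)$. If in addition $\hBP^*(BG)$ is concentrated in even degrees, then so is $\hBP^*(BH)$.
\end{prop}

\begin{proof}
By induction on the rank of the subgroup, we may assume that we are in the situation of \ref{setup}. For the first statement, call a homogeneous class \emph{bad} if it is torsion. For the second, call it bad if it is torsion or has odd degree. We must show that bad classes on $BH$ are zero.

The first assertion of Lemma \ref{landweber} passes to inverse limits, so it holds for every complex $X$ of finite type. The Gysin sequence of $B\Z/p \to B\Gm$ then gives
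\[
\hBP^*(B\Z/p \times X) = \hBP^*(X)[[c]]/[p](c).
\]
This ring is even if $\hBP^*(X)$ is. It is also torsion-free if $\hBP^*(X)$ is. To see this, suppose that $p y = [p](c)\, z$. Multiplication by $[p](c)$ is injective on $(\hBP^*(X)/p)[[c]]$, which is contained in $\hBP^*(X; \Z/p)[[c]]$. So $p$ divides $z$, and $y$ is a multiple of $[p](c)$.

We apply this to the Borel construction $X = M_{hR}$. By \ref{setup}(1), $B\Z/p \times X$ has no nonzero bad classes. So for every bad class $y$ on $B\Z/p \times BH$ we have $\iota_* y = 0$, and hence $e(\nu)\, y = \iota^* \iota_* y = 0$, where $e$ denotes the top Chern class. The automorphism $\theta$ permutes the bad classes, so they are also killed by
\[
e' := e\Big( \bigoplus\nolimits_k \psi^k \otimes \nu_k \Big).
\]

Now let $x$ be a bad class on $BH$ and take $y = 1 \times x$. Restrict to a finite connected subcomplex $X'$ of $BH$, and put $\mathcal{M} = \hBP^*(X')$. Modulo the nilpotent ideal of reduced classes in $\mathcal{M}$, we have $e' = \prod_k [k](c)^{\dim \nu_k}$, which is a unit times a power of $c$. So $e'$ is invertible in $\mathcal{M}((c))$, and $x$ maps to zero in $\mathcal{M}((c))/[p](c)$. By Lemma \ref{landweber}, $x$ vanishes on $X'$. Since $X'$ was arbitrary, $x = 0$.
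\end{proof}

\section{Cobordism of $BE_8$ and $B\PGL_n$} \label{top.sec}

\begin{thm} \label{top.thm}
\begin{enumerate}
\item Let $p = 2$, and let $G$ be $E_8$, $\HSpin_{16}$, or any other reductive group with $C \subset G \subset E_8$. Then $MU^*(BG)$ contains a nonzero element of odd degree or an element of order $2$.
\item Let $G = \PGL_n$, where $p^3$ divides $n$. Then $MU^*(BG)$ contains an element of order $p$.
\end{enumerate}
The same statements hold for $BP^*(BG)$ and for $\hBP^*(BG)$.
\end{thm}

\begin{proof}
For $\hBP$, combine \ref{between} and Propositions \ref{bad} and \ref{inherit}.

Let $E$ be $MU$ or $BP$. If $E^*(BG)$ has no $p$-torsion, then its $p$-adic completion is the cohomology of $BG$ for the $p$-completed spectrum. That completion is torsion-free, and it is even if $E^*(BG)$ is. Since $\hBP$ is a retract of the $p$-completion of $E$, the statements for $E$ follow.
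\end{proof}

\begin{cor}
For $G$ and $p$ as in Th.~\ref{top.thm}, the Morava $K$-theory $K(s)^*(BG)$ is nonzero in odd degrees for all sufficiently large $s$.
\end{cor}

\begin{proof}
Ravenel, Wilson, and Yagita \cite[\S1]{RWY} prove the following for a space $X$ of finite type. If $K(s)^*(X)$ is even for infinitely many $s$, then it is even for all $s > 0$. In that case $\hBP^*(X)$ is even and Landweber flat, and in particular it is torsion-free.
\end{proof}

\part{Chow rings}

\section{Extension of the base field} \label{chow.sec}

Write $\Ch^*$ for $\CH^*/p$. A class in $\Ch^*(BH_F)$ is \emph{constant} if it comes from $\Ch^*(BH)$. We consider the following property of a group $H$:
\begin{equation} \label{K}
\text{\emph{For every field $F$, every class in $\Ch^*(BH_F)$ is constant.}}
\end{equation}

The next lemma is due to Totaro \cite[\S2]{To:motive}. We give the argument in the form we need.

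\begin{lem} \label{totaro}
If $H$ satisfies \eqref{K}, then every unramified invariant of $H$ with values in $H^d(-, \Z/p)$, $d > 0$, vanishes on the generic torsor.
\end{lem}

\begin{proof}
Let $X$ be an approximation of $BH$ and put $F_0 = \CC(X)$. The map $\Ch^*(BH_F) \to \Ch^*(X_F)$ is onto for every $F$, so all classes on $X_F$ are constant.

Let $W$ be a smooth projective variety and $w$ an unramified class in $H^d(\CC(W), \Z/p)$. Evaluation at closed points followed by corestriction defines a homomorphism
\[
\langle -, w \rangle \colon \Ch_0(W_{F_0}) \to H^d(F_0, \Z/p),
\]
see \cite{M:unram}. We claim that it is always zero. The lemma follows, by taking for $W$ a smooth projective model of $X$ and evaluating at its generic point.

We use induction on $r = \dim W$. If $r = 0$, then $w = 0$. Let $r > 0$, and extend a given zero-cycle to a class $z \in \Ch^r(X \times W)$. Its restriction to $X_{\CC(W)}$ is constant. So $z = z_0 \times W + z'$, where $z_0 \in \Ch^r(X)$ and $z'$ is supported on $X \times W'$ for a proper closed subset $W'$ of $W$. The first term vanishes over the generic point of $X$, because $r > 0$. Each closed point of $W'_{F_0}$ lies over the generic point of a subvariety of $W'$, so it comes from a resolution of that subvariety. The induction hypothesis, applied to these resolutions, proves the claim.
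\end{proof}

The following is the analogue of Prop.~\ref{inherit}. It is close to Hemminger's computation of Lannes's $T$-functor on Chow rings \cite{He}.

\begin{prop} \label{chow.inherit}
If $G$ satisfies \eqref{K}, then so does the centralizer $H$ of every elementary abelian $p$-subgroup of $G$.
\end{prop}

\begin{proof}
Again we may assume that we are in the situation of \ref{setup}. Fix $F$, and let $\mathcal{Q}$ be the quotient of $\Ch^*(BH_F)$ by the constant classes. It is a module over $\Ch^*(BH)$.

By \ref{setup}(1), every $R$-equivariant class on $M_F$ is constant. So $e(\nu)\, x = \iota^* \iota_* x$ is constant for every $x \in \Ch^*(BH_F)$. That is, $e(\nu)$ annihilates $\mathcal{Q}$.

We have $\Ch^*(B(\Z/p \times H)_F) = \Ch^*(BH_F)[c]$, where $c = c_1(\psi)$. Its quotient by the constant classes is $\mathcal{Q}[c]$. This module is annihilated by $e(\nu)$, and therefore also by $\theta^* e(\nu)$, because $\theta$ is defined over $\CC$. By \ref{setup}(2), $\theta^* e(\nu)$ is a polynomial in $c$ with leading coefficient $\prod_k k^{\dim \nu_k} \in \F_p^\times$. Multiplication by such a polynomial on $\mathcal{Q}[c]$ is injective. Hence $\mathcal{Q} = 0$.
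\end{proof}

\begin{thm} \label{chow.thm}
Let $G$ and $p$ be as in Th.~\ref{top.thm}.
\begin{enumerate}
\item There is a smooth complex variety $W$ for which the product map
\[
\CH^*(BG) \otimes \CH^*(W) \to \CH^*(BG \times W)
\]
is not surjective, even modulo $p$.
\item There are a field $F$ and an integer $i$ such that $\CH^i(BG_F)/p$ is infinite. In particular, the ring $\CH^*(BG_F)$ is not finitely generated.
\item The motive of $BG$ is not mixed Tate.
\end{enumerate}
\end{thm}

\begin{proof}
By Th.~\ref{C.thm}, Prop.~\ref{pgl.prop}, and Lemma \ref{totaro}, the groups $C$ and $C'$ do not satisfy \eqref{K}. By Prop.~\ref{chow.inherit}, neither does $G$. Every cycle is defined over a finitely generated field. So there are a smooth variety $W$ and a class $x \in \Ch^i(BG \times W)$ whose restriction to $BG_{\CC(W)}$ is not constant. This proves (1).

For (2), let $F$ be the union of the fields $\CC(W^r)$, and let $x_j \in \Ch^i(BG_F)$ be the pullback of $x$ along the $j$-th projection. Suppose that $\sum a_j x_j = 0$ with $a_s \ne 0$. This relation holds on $BG \times U$ for a nonempty open subset $U$ of some $W^r$. Choose a point of $U$, and restrict to the slice through it on which only the $s$-th coordinate varies. There the classes $x_j$ with $j \ne s$ are constant. So $x$ is constant over $\CC(W)$, a contradiction. Thus the $x_j$ are linearly independent.

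If the motive of $BG$ were mixed Tate, then the map in (1) would be an isomorphism for every $W$ by \cite{To:motive}. This gives (3).
\end{proof}

\section{Two questions} \label{ques.sec}

Theorem \ref{top.thm}(1) does not say which half of the Kono--Yagita conjecture fails for $E_8$.

\begin{ques}
Is $MU^*(BE_8)$ nonzero in some odd degree? The proof of Prop.~\ref{bad} shows that $\hBP^7(BC)$ is nonzero if the class $\partial_2 \partial_1 \lambda$ vanishes, and that $\hBP^*(BC)$ has torsion if it does not. We have not determined which of these occurs.
\end{ques}

\begin{ques}
Is $BE_8$ or $B\PGL_8$ retract rational? Our unramified classes live on centralizers, so the results above do not decide this. See \cite{Be} for the present state of the rationality problem for $\PGL_n$.
\end{ques}

\end{document}
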